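\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cR{\mathcal R}
\newcommand\ii{\mathrm i}
\DeclareMathOperator\Ric{Ric}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\diam{diam}
\DeclareMathOperator\Alb{Alb}
\DeclareMathOperator\Ent{Ent}
\newcommand{\proofpart}[2]{\par\medskip\noindent\fbox{Part #1: #2}\par\nobreak\smallskip}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}{Corollary}
\renewcommand{\thecorintro}{\Alph{corintro}}
\theoremstyle{definition}
\newtheorem*{questionintro}{Question}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Notation}{Notation}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
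\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Small eigenvalues on one-forms]{Small eigenvalues on one-forms and the Albanese torus of collapsing manifolds with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how many eigenvalues of the Hodge Laplacian on $1$-forms can tend to zero, and how fast, when closed $n$-manifolds collapse with bounded diameter and Ricci curvature bounded below. First, we bound the volume by the volume of the Albanese torus times one factor for each small positive eigenvalue. It follows that the product of these eigenvalues is at least $c\cdot\vol^{\max\{2,n-3\}}$, up to logarithms when $n=5$. Then we show that at most $b_1(X)+n-\dim X$ eigenvalues tend to zero, where $X$ is the limit space. Finally, we show that the exponent is optimal in every dimension $n\geq3$.
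\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A lower bound on the Ricci curvature and an upper bound on the diameter keep the first positive eigenvalue of the Laplacian on functions away from zero \cite{LY80}. Bochner's formula for $1$-forms also involves only the Ricci tensor, but the corresponding statement is false. Colbois and Courtois \cite{CC90} observed that positive eigenvalues on $1$-forms may tend to zero when the volume does, even with bounded sectional curvature. How these \emph{small eigenvalues} compare with the volume is one of the main questions of the subject (see \cite[Question 1.3]{J06}). This paper treats the following version of it.

\begin{questionintro}
Consider closed $n$-manifolds with bounded diameter and Ricci curvature bounded below. How many eigenvalues on $1$-forms can tend to zero, and at what rate in terms of the volume?
\end{questionintro}

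Section \ref{s:history} reviews earlier work, and Section \ref{s:alb} recalls the Albanese torus. Section \ref{s:idea} explains the method and its origins. The results are stated in Section \ref{s:results}.

\subsection{Small eigenvalues}\label{s:history}

\begin{Notation}
For $n\geq3$ and $K\geq0$, let $\cM(n,K)$ be the class of closed connected Riemannian $n$-manifolds with $\Ric\geq-K$ and $\diam\leq1$. (Other diameter bounds reduce to this one by scaling.) We write $0<\lambda_1\leq\lambda_2\leq\cdots$ for the \emph{positive} eigenvalues of the Hodge Laplacian on $1$-forms, repeated according to multiplicity.
\end{Notation}

Under two-sided sectional curvature bounds, a lower volume bound gives a lower bound on $\lambda_1$ \cite{CC90} (see also \cite{Ma}). For circle bundles collapsing to their base, the small eigenvalues have the order of $\vol^2$ \cite{CC00}. Jammes \cite{J04} proved $\lambda_1\geq c\vol^2$ for principal torus bundles collapsing with bounded curvature to a fixed base, with $c$ depending on the base. He asked whether this bound extends to other families of manifolds. Still with bounded sectional curvature, Lott \cite{Lo} estimated the number of small eigenvalues in terms of the limit space.

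The published results under Ricci bounds exclude collapse. Honda and Mondino \cite{HM1} proved by compactness that $\lambda_1\geq c(v)>0$ if $n\leq4$, $|\Ric|\leq1$, $\diam\leq1$ and $\vol\geq v$. They conjectured the same in all dimensions with only a lower Ricci bound (see also \cite{HM2}). Bhattacharya, Maity and Tiwari \cite{BMT} obtained estimates from lower bounds on the Ricci curvature and the injectivity radius.

\subsection{The Albanese torus}\label{s:alb}

Let $m$ be the Riemannian measure of $M$, normalized to have mass one. Let $\mathcal H$ be the space of harmonic $1$-forms with the norm of $L^2(m)$. Integration maps $H_1(M;\Z)$ onto a lattice $\Lambda$ in the Euclidean space $\mathcal H^*$.

\begin{Definition}
The \emph{Albanese torus} of $M$ is the flat torus $\Alb(M)\coloneqq\mathcal H^*/\Lambda$. If $b_1(M)=0$, its volume is $1$ by convention.
\end{Definition}

On $\cM(n,K)$, the volume of $\Alb(M)$ is bounded above (see Section \ref{s:lattice}).

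\subsection{Lifts and souls}\label{s:idea}

Our strategy has a parallel in the work of Mondino and Navarro \cite{MN} on moduli spaces of $\mathrm{RCD}(0,N)$-structures. They lift a structure to the universal cover, which splits into a Euclidean factor, giving the Albanese variety, and a compact factor, the soul. To prove that both vary continuously, they bound the diameter of the souls along a convergent sequence. The reason for the bound is that a long soul would produce one Euclidean direction too many.

Our scheme for small eigenvalues is similar. A coexact eigenform with small eigenvalue is almost closed, so it should unwind $M$ as an Albanese coordinate does. Its periods are not discrete, so we replace the covering space by a principal bundle $E\to M$ with compact abelian group, whose connection is built from the eigenforms. The smaller the eigenvalues, the longer we can make the fibres. If $E$ had large diameter, it would carry an extra Albanese direction, namely a map to the circle with small horizontal differential. Coexactness forbids this. So $E$ is all soul, and its diameter is uniformly bounded. An upper bound on the volume of $E$ then gives the theorems. No statement of \cite{MN} is needed in the proofs.

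The main difficulty is that $E$ has no uniform lower Ricci bound. We prove a Li--Yau inequality and an entropy inequality for heat flows on $E$ with limited frequencies along the fibres. They replace the Bishop--Gromov and Bishop inequalities.

Several ideas are borrowed. Bounding the volume by comparison in a cover goes back to Anderson \cite{A90}. Our diameter bound is a relative of the diameter ratio theorem of Kapovitch and Wilking \cite{KW}, and uses Ruzsa's covering argument \cite{Ruz}. Li--Yau inequalities were proved for horizontal Laplacians in \cite{BG}, and with Kato-type curvature terms in \cite{ZZ,Ca}; we use an auxiliary function as in \cite{ZZ}. The entropy computation is modelled on \cite{Ni}. A different link between magnetic fields and Hodge eigenvalues is studied in \cite{Rud}.

\subsection{Main results}\label{s:results}

For $0<\lambda\leq1$, set
\[
\Psi(\lambda)\coloneqq
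\begin{cases}
\lambda^{1/2}&\text{if }n=3,4,\\
(\lambda\log(e/\lambda))^{1/2}&\text{if }n=5,\\
\lambda^{1/(n-3)}&\text{if }n\geq6.
\end{cases}
\]
The first result says that the Albanese torus and the small eigenvalues each take a separate share of the volume.

\begin{thmintro}\label{thmA}
There is $C=C(n,K)$ such that every $M\in\cM(n,K)$ satisfies
\[
\vol(M)\leq C\,\vol(\Alb(M))\prod_{j:\ \lambda_j\leq1}\Psi(\lambda_j).
\]
\end{thmintro}

\begin{corintro}\label{corA}
There is $c=c(n,K)>0$ such that, for every $M\in\cM(n,K)$ of volume $v$ and every $k\geq1$,
\[
\lambda_1\cdots\lambda_k\geq c\,v^{\max\{2,n-3\}}\quad\text{if }n\neq5,
\qquad
\lambda_1\geq\frac{c\,v^2}{\log(2+1/v)}\quad\text{if }n=5.
\]
\end{corintro}

In particular, the inequality conjectured in \cite{HM1} holds. The point of Corollary \ref{corA} is that it remains sharp under collapse and controls all the small eigenvalues at once. The next result counts them.

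\begin{thmintro}\label{thmB}
Let $M_i\in\cM(n,K)$ converge to $X$ in the Gromov--Hausdorff sense. If the lowest $j$ eigenvalues of the Hodge Laplacian on $1$-forms of $M_i$, zero eigenvalues included, tend to $0$, then
\[
j\leq b_1(X)+n-\dim X.
\]
Here $b_1(X)$ is the rank of $H_1(X;\Z)$, and $\dim X$ is the Hausdorff dimension.
\end{thmintro}

For collapse with bounded sectional curvature to a smooth limit, this inequality is due to Lott \cite{Lo}. For the zero eigenvalues alone, with the rectifiable dimension of $X$, it is due to Zamora \cite{Za}. Equality holds for products of collapsing Berger spheres and flat tori. Our last result shows that the exponent in Corollary \ref{corA} is the right one.

\begin{thmintro}\label{thmC}
For every $n\geq3$, there are closed $n$-manifolds with $\diam\leq1$, uniformly bounded Ricci curvature and volume $v\to0$, such that $\lambda_1\leq C(n)\,v^{\max\{2,n-3\}}$. For $n\geq6$, they can be chosen with $\sup|\Ric|\to0$.
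\end{thmintro}

So, under a lower Ricci bound, the inequality $\lambda_1\geq c\vol^2$ considered by Jammes is true for $n\leq4$ and false for $n\geq6$. We do not know whether the logarithm is needed for $n=5$.

Section \ref{s:prelim} constructs the bundle $E$ and a heat flow on it. Section \ref{s:proofs} contains the proofs of the results above.

\section{Preliminaries}\label{s:prelim}

We use the following conventions from now on:
\begin{itemize}
\item $M\in\cM(n,K)$, and integrals and $L^2$-norms on $M$ are taken with respect to $m$;
\item $c$ and $C$ are positive constants depending only on $n$ and $K$;
\item $\Delta=\operatorname{tr}\nabla^2$, $P_t=e^{t\Delta}$, and $p_t$ is the kernel of $P_t$ with respect to $m$;
\item for a $2$-form, $|F|^2=\sum_{i<j}F_{ij}^2$, so that $|\iota_WF|\leq|F||W|$.
\end{itemize}

In Section \ref{s:heat}, we attach a length scale to each eigenform. In Section \ref{s:lattice}, we build a finite cover from the Albanese lattice. Sections \ref{s:lift} and \ref{s:flow} introduce the lift and its heat flow.

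\subsection{Heat kernel and eigenforms}\label{s:heat}

We need the following estimates of Li and Yau \cite{LY80,LY86}. The first positive eigenvalue of $-\Delta$ is at least $c$, and
\begin{equation}\label{e:upper}
p_t(x,y)\leq C/m(B_{\sqrt t}(x))\qquad(0<t\leq2).
\end{equation}
In particular, $p_t\leq C(n,K,t)$ for fixed $t$. If $\phi\geq0$ and $\Delta\phi\geq-C\phi$, then $\phi\leq e^CP_1\phi$, and so
\begin{equation}\label{e:mean}
\sup\phi\leq C\int\phi.
\end{equation}
On any closed $n$-manifold with $\Ric\geq-K$, the Li--Yau inequality $|\nabla\log p_t|^2-2\partial_t\log p_t\leq C/t$ holds for $t\leq1$. Integrating it against $p_t(x,\cdot)$ gives the first of the bounds
\begin{equation}\label{e:fisher}
\int\frac{|\nabla p_t(x,\cdot)|^2}{p_t(x,\cdot)}\leq\frac Ct,
\qquad
\int d(x,\cdot)\,p_t(x,\cdot)\leq C\sqrt t.
\end{equation}
The second follows by differentiating in $t$ and using the Cauchy--Schwarz inequality.

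The heat operator on $1$-forms at time $1$ has trace at most $ne^K\int p_1(x,x)\leq C$. Hence at most $k_0=k_0(n,K)$ eigenvalues lie in $[0,1]$ (compare \cite{Li}). If $\omega$ is an eigenform with eigenvalue in $[0,1]$, Bochner's formula and \eqref{e:mean} give
\begin{equation}\label{e:bochner}
\Delta|\omega|^2\geq2|\nabla\omega|^2-2(K+1)|\omega|^2,
\qquad
\sup|\omega|\leq C\|\omega\|.
\end{equation}
Exact eigenforms come from eigenfunctions, so their eigenvalues are at least $c$. We can therefore concentrate on coexact ones.

\begin{Definition}\label{d:scale}
Let $\omega$ be a coexact eigenform with $\|\omega\|=1$ and eigenvalue $\lambda\leq1$, and let $F=d\omega$. The \emph{scale} of $\omega$ is
\[
\rho\coloneqq\sup_M\int_0^1P_t|F|\,dt+\sup_M\Big(\int_0^1t\,P_t(|F|^2)\,dt\Big)^{1/2}.
\]
\end{Definition}

Since $|F|^2\leq2|\nabla\omega|^2$, we have $|F|^2\leq\Delta|\omega|^2+C$ by \eqref{e:bochner}. Applying $\int_0^1P_t\,dt$, and recalling that $\int|F|^2=\lambda$, we get
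\begin{equation}\label{e:rho}
\int_0^1P_t(|F|^2)\,dt\leq C,
\qquad
\sqrt{\lambda/2}\leq\rho\leq C.
\end{equation}

\subsection{The Albanese lattice}\label{s:lattice}

Let $b=b_1(M)\leq k_0$. Let $\sigma_1\leq\dots\leq\sigma_b$ be the successive minima of $\Lambda$, attained by linearly independent vectors $e_1,\dots,e_b\in\Lambda$. By \eqref{e:bochner}, a loop of length $\ell$ defines a vector of $\Lambda$ of norm at most $C\ell$. Loops of length at most $3$ generate $\pi_1(M)$, so $\sigma_b\leq C$. Minkowski's second theorem and Hadamard's inequality give
\begin{equation}\label{e:mink}
c\prod_l\sigma_l\leq\vol(\Alb(M))\leq|\det(e_1,\dots,e_b)|\leq\prod_l\sigma_l\leq C.
\end{equation}
Thus the $e_l$ span a sublattice of index $\nu\leq C$, and by Cramer's rule the dual basis satisfies
\begin{equation}\label{e:dual}
|e_l^*|\leq C/\sigma_l,\qquad \nu e_l^*(\Lambda)\subset\Z.
\end{equation}

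\begin{Notation}
Let $N_l=\lceil1/\sigma_l\rceil$, so that $|N_le_l|\leq C$. Let $\Lambda'$ be the lattice spanned by the $N_le_l$, and let $\Gamma=\Lambda/\Lambda'$. We denote by $\hat M\to M$ the connected Riemannian cover with deck group $\Gamma$, and by $\hat m$ its normalized measure.
\end{Notation}

\begin{Lemma}\label{l:cover}
If $\hat x\in\hat M$ lies over $x$ and $r>0$, then $\hat m(B_r(\hat x))\leq C\,m(B_r(x))\prod_l(r+\sigma_l)$.
\end{Lemma}

\begin{proof}
Two points of $B_r(\hat x)$ in the same fibre differ by the class of a vector of $\Lambda$ of norm at most $Cr$. By \eqref{e:dual}, there are at most $C\prod_l(1+r/\sigma_l)$ such vectors. On the other hand, each fibre has $|\Gamma|\geq\prod_l\sigma_l^{-1}$ points.
\end{proof}

\subsection{The lift}\label{s:lift}

Let $\epsilon=\epsilon(n,K)\in(0,1/16]$ be a small constant. It is chosen in Lemmas \ref{l:gap} and \ref{l:LY}, and the constants in their proofs do not depend on it.

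\begin{Definition}\label{d:adm}
\emph{Admissible data} consist of:
\begin{itemize}
\item a radius $r\in(0,1]$;
\item orthonormal coexact eigenforms $\omega^1,\dots,\omega^k$ ($0\leq k\leq k_0$), with eigenvalues $\lambda^a\leq1$ and scales $\rho_a$;
\item numbers $L_a\in[1,1/r]$ such that $\sum_aL_a\rho_a\leq\epsilon$.
\end{itemize}
\end{Definition}

Fix such data, and let $F^a=d\omega^a$ and $V=\sum_aL_a|F^a|$. Definition \ref{d:scale} and \eqref{e:rho} give
\begin{equation}\label{e:V}
\int_0^1P_tV\,dt\leq\epsilon,
\qquad
\int_0^1(t+r^2)P_t(V^2)\,dt\leq C,
\qquad
\sum_aL_a\lambda^a\leq2\epsilon.
\end{equation}

\begin{Definition}
Let $\T^k=(\R/2\pi\Z)^k$, with coordinates $\tau_a$. The \emph{lift} of $M$ associated with the data is
\[
E=\hat M\times\T^k,\qquad g_E=g+\sum_aL_a^2(d\tau_a-\omega^a)^2.
\]
\end{Definition}

The compact abelian group $G=\Gamma\times\T^k$ acts freely and isometrically on $E$, with quotient $M$. The normalized measure $\bar m$ of $E$ is the product of $\hat m$ and the Haar probability measure of $\T^k$. Integrals on $E$ refer to $\bar m$.

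Write $\partial_a=\partial/\partial\tau_a$. For a tensor $Y$ on $\hat M$ depending on $\tau$, we define
\[
D_iY=\nabla_iY+\sum_a\omega^a_i\,\partial_aY,\qquad\Delta_HY=D_iD_iY,
\]
in an orthonormal frame, summing over repeated frame indices. One can integrate $D$ by parts, and
\[
|\nabla^Eu|^2=|Du|^2+\sum_aL_a^{-2}|\partial_au|^2,
\qquad
\Delta_E=\Delta_H+\sum_aL_a^{-2}\partial_a^2.
\]
On functions, $D_iD_j-D_jD_i=\sum_aF^a_{ij}\partial_a$. On tensors, the usual curvature term is added. Commuting derivatives twice and using $\nabla_iF^a_{ij}=-\lambda^a\omega^a_j$, we obtain
\begin{equation}\label{e:comm}
\Delta_HD_ju=D_j\Delta_Hu+\Ric_{ji}D_iu+\sum_a\big(2F^a_{ij}D_i\partial_au-\lambda^a\omega^a_j\,\partial_au\big).
\end{equation}

\subsection{A heat flow on the lift}\label{s:flow}

Fix $\theta=\theta(n,K)\in(0,1/2]$ with $(1-\theta^2)^{-k_0}\leq1+1/24$. Below, $|\tau|$ is the distance to $0$ in $\R/2\pi\Z$.

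\begin{Lemma}\label{l:noise}
For every $L\geq1$, there is a positive trigonometric polynomial $\eta_L$ of mean $1$ and degree at most $\theta L$ such that $|\eta_L^{(j)}|\leq(\theta L)^j\eta_L$ for all $j\geq0$, and the mean of $|\tau|\eta_L$ is at most $C/L$.
\end{Lemma}

\begin{proof}
See the Appendix.
\end{proof}

Fix $\hat x\in\hat M$, and let $q$ be the heat kernel of $(\hat M,\hat m)$ at time $r^2$ with pole $\hat x$. Let $u_t=u(\cdot,t)$ be the solution of
\[
\partial_tu=\Delta_Hu,\qquad u_0(y,\tau)=q(y)\prod_a\eta_{L_a}(\tau_a).
\]
It exists and is smooth, because the equation splits into finitely many Fourier modes in $\tau$, each of which solves a parabolic equation on $\hat M$. We have $\int u_t=1$, and the mean of $u_t$ over $\T^k$ solves the heat equation on $\hat M$.

For $\alpha\in\mathbb N^k$, let $u^\alpha=\prod_a(L_a^{-1}\partial_a)^{\alpha_a}u$. These functions solve the same equation as $u$. By the weak maximum principle,
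\begin{equation}\label{e:band}
u>0,\qquad|u^\alpha|\leq\theta^{|\alpha|}u.
\end{equation}

\begin{Notation}
We set $f=\log u$, $\cL=\Delta_H+2D_{Df}-\partial_t$, $I(t)=\int|Df|^2u_t$, and $\Ent(u_t)=\int u_t\log u_t$.
\end{Notation}

For any tensor $Y$ and any function $\phi$, direct computations give
\begin{equation}\label{e:L}
\cL(Y/u)=u^{-1}(\Delta_H-\partial_t)Y,
\qquad
\frac d{dt}\int\phi u=-\int(\cL\phi)u,
\qquad
\frac d{dt}\Ent(u_t)=-I.
\end{equation}

\section{Proof of the main results}\label{s:proofs}

\subsection{Proof of Theorem \ref{thmA}}

We keep the admissible data fixed until Proposition \ref{p:ball}. The first step rules out an extra Albanese direction on $E$.

\begin{Lemma}\label{l:gap}
If $\epsilon$ is small enough, the first positive eigenvalue of $-\Delta_E$ is at least $c$.
\end{Lemma}

\begin{proof}
Since $G$ is abelian, it suffices to consider eigenfunctions $\psi=\phi(y)e^{\ii\langle s,\tau\rangle}$, where $s\in\Z^k$ and $\phi$ transforms under $\Gamma$ by a character $\chi$. If $s=0$ and $\chi=1$, then $\psi$ is an eigenfunction of $M$, and the bound is known. Assume that $(s,\chi)\neq(0,1)$.

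We have $\Delta_H\psi=-\mu\psi$ for some $\mu\geq0$, and the eigenvalue of $\psi$ is $\mu+\sum_as_a^2/L_a^2$. So we may assume $\mu\leq1$ and $|s_a|\leq L_a$. Normalize $\int|\psi|^2=1$, so that $\int|D\psi|^2=\mu$.

Both $|\psi|^2$ and $\Phi=|D\psi|^2$ are functions on $M$. Since $\Delta|\psi|^2\geq-2|\psi|^2$, we have $|\psi|\leq C$ by \eqref{e:mean}. Then \eqref{e:comm}, \eqref{e:bochner} and \eqref{e:V} give
\[
\Delta\Phi\geq-(3+2K+4V)\Phi-C\epsilon^2.
\]
Let $\beta^2=\sup\Phi$ and $t_1=(12+8K)^{-1}$. From $\Phi=P_{t_1}\Phi-\int_0^{t_1}P_t\Delta\Phi\,dt$, we obtain
\[
\beta^2\leq C\mu+(\tfrac14+4\epsilon)\beta^2+C\epsilon^2.
\]
Hence $\beta^2\leq C(\mu+\epsilon^2)$. It remains to show that $\beta\geq c$.

Suppose that $\beta<1/2$. The function $|\psi|$ is $\beta$-Lipschitz on $M$ and takes the value $1$, so $|\psi|\geq1/2$. The form $\vartheta=\operatorname{Im}(d\phi/\phi)$ is therefore a smooth closed form on $M$, and
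\[
\vartheta+\sum_as_a\omega^a=\operatorname{Im}(D\psi/\psi).
\]
Closed and coexact forms are orthogonal, so $\|\vartheta\|^2+|s|^2\leq4\beta^2<1$. Thus $s=0$.

Let $\xi\in\mathcal H$ be the harmonic part of $\vartheta$, so that $\|\xi\|\leq2\beta$. By the definition of $\vartheta$, we have $e^{\ii\xi(\gamma)}=\chi(\gamma)$ for all $\gamma\in\Lambda$. In particular, $\xi(N_le_l)\in2\pi\Z$ for every $l$. Since $\chi\neq1$, one of these numbers is non-zero. Hence $2\pi\leq C\beta$.
\end{proof}

The second step is a Li--Yau inequality. The term $F^a_{ij}D_i\partial_au$ in \eqref{e:comm} has one derivative too many, so we estimate all the $Du^\alpha$ together.

\begin{Lemma}\label{l:LY}
If $\epsilon$ is small enough, then $|\nabla^Ef|^2-5\partial_tf\leq C/t$ for $0<t\leq3$.
\end{Lemma}

\begin{proof}
Let $\delta=1/(400n)$ and $A=6+1/\delta$, and assume that $16A\epsilon\leq1$.

\proofpart{I}{An auxiliary function}
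Choose a smooth function $V'$ on $M$ with $V\leq V'\leq V+\epsilon$, and let $\phi=\int_0^1P_tV'\,dt$. Then $0\leq\phi\leq2\epsilon$ and $\Delta\phi=P_1V'-V'$. Moreover, $P_1V'\leq C\int V'=C\int\phi\leq C$. Since $1\leq1+8A\phi\leq2$, the function $h=A^{-1}\log(2/(1+8A\phi))$ satisfies $0\leq h\leq1/6$ and
\begin{equation}\label{e:h}
\Delta h-A|\nabla h|^2=\frac{-8\Delta\phi}{1+8A\phi}\geq4V-C.
\end{equation}

\proofpart{II}{A differential inequality}
Let $w_\alpha=u^\alpha/u$ and $W_\alpha=Du^\alpha/u$. Define $Q_0=|Df|^2=|W_0|^2$ and
\[
Q=\sum_\alpha|W_\alpha|^2,\quad
Y=\sum_\alpha|DW_\alpha|^2,\quad
\cR=\sum_{\alpha\neq0}w_\alpha^2,\quad
S=\sum_{\alpha\neq0}|Dw_\alpha|^2.
\]
These series converge with all their derivatives, since $u$ has degree at most $\theta L_a$ in $\tau_a$. By \eqref{e:band} and the choice of $\theta$, we have $\cR\leq1/24$. For $\alpha\neq0$, we have $W_\alpha=Dw_\alpha+w_\alpha Df$, so
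\begin{equation}\label{e:QS}
Q\leq2Q_0+2S,\qquad S\leq2Q.
\end{equation}
By \eqref{e:L}, $\cL w_\alpha=0$ and $\cL\partial_tf=0$. Hence $\cL\cR=2S$. Let $1_a$ be the $a$-th unit multi-index. By \eqref{e:L} and \eqref{e:comm},
\[
\cL W_\alpha=\Ric(W_\alpha)+\sum_aL_a\big(2\,\iota_{W_{\alpha+1_a}}F^a-\lambda^aw_{\alpha+1_a}\omega^a\big).
\]
We pair with $W_\alpha$, sum over $\alpha$, and use the Cauchy--Schwarz inequality and \eqref{e:V}. This gives
\[
\cL Q\geq2Y-(4V+C)Q-C.
\]

Let $H=h+\cR$, so that $1\leq e^H\leq2$. From $|DQ|^2\leq4QY$, we get $2|\langle DH,DQ\rangle|\leq Y+4|DH|^2Q$. Therefore
\[
e^{-H}\cL(e^HQ)\geq Y+\big(\cL H-3|DH|^2-4V-C\big)Q-C.
\]
We also have
\[
\cL H\geq\Delta h-\delta Q_0-\delta^{-1}|\nabla h|^2+2S,
\qquad
3|DH|^2\leq6|\nabla h|^2+24\cR S\leq6|\nabla h|^2+S.
\]
Together with \eqref{e:h}, these yield
\begin{equation}\label{e:main}
e^{-H}\cL(e^HQ)\geq Y+SQ-\delta Q_0Q-CQ-C.
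\end{equation}

\proofpart{III}{The maximum principle}
Let $Z=e^HQ-5\partial_tf$. Since $\partial_tf=\Delta_Hf+Q_0$, \eqref{e:QS} gives $Z+Q_0\leq4S+5|\Delta_Hf|$. Moreover, $Y\geq(\Delta_Hf)^2/n$ and $SQ\geq S^2/2$. So, wherever $Z\geq0$,
\[
Z^2+Q_0^2+S^2\leq33S^2+50(\Delta_Hf)^2\leq66n\,(Y+SQ).
\]
We have $Q_0Q\leq3(Q_0^2+S^2)$ and $3\delta<1/(132n)$. Thus the negative terms involving $Q$ in \eqref{e:main} can be absorbed, and $\cL Z\geq cZ^2-C$ wherever $Z\geq0$.

At a positive maximum of $tZ$ on $E\times[0,3]$, we have $0\geq\cL(tZ)=t\cL Z-Z$. It follows that $tZ\leq C$. Finally, $Q_0\leq e^HQ$, and $|\nabla^Ef|^2\leq Q_0+k_0$ by \eqref{e:band}.
\end{proof}

We now fix $\epsilon$. Integrating Lemma \ref{l:LY} along a geodesic of $E$ gives the Harnack inequality
\begin{equation}\label{e:harnack}
u_t(z_1)\leq Ce^{2d_E(z_1,z_2)^2}u_{t+1}(z_2)\qquad(t=1,2).
\end{equation}
The next result is the counterpart of the bound on the souls in \cite{MN}.

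\begin{Proposition}\label{p:soul}
We have $\diam(E)\leq C$ and $\sup u_1\leq C$.
\end{Proposition}

\begin{proof}
Let $z=(\hat x,0)$, and let $v(R)$ be the measure of the closed ball of radius $R$ around $z$.

\proofpart{I}{Doubling}
Since $L_a\leq1/r$, we have $d_E(z,(y,\tau))\leq Cd(\hat x,y)/r+\sum_aL_a|\tau_a|$. So $\int d_E(z,\cdot)u_0\leq C$, by \eqref{e:fisher} and Lemma \ref{l:noise}. Integrating Lemma \ref{l:LY} against $u$ gives $I(t)\leq C/t$. Hence
\[
\frac d{dt}\int d_E(z,\cdot)\,u_t\leq\sqrt{I(t)}\leq\frac C{\sqrt t}.
\]
Thus there is an integer $R_0\in[2,C]$ such that half of the mass of $u_1$ lies within distance $R_0$ of $z$. By \eqref{e:harnack}, we have $1\leq Cv(R_0)u_2(z)$, and also $v(R)u_2(z)\leq Ce^{2R^2}\int u_3$. Therefore
\begin{equation}\label{e:doubling}
v(R)\leq Ce^{2R^2}v(R_0)\qquad(R>0).
\end{equation}

\proofpart{II}{Polynomial growth}
Let $G_R=\{\gamma\in G:d_E(z,\gamma z)\leq R\}$. These sets are symmetric, and $G_R+G_{R'}\subset G_{R+R'}$. We write $|\cdot|$ for the Haar probability measure of $G$, and $jB$ for the $j$-fold sum of a set $B$. Every point of $E$ is within distance $1$ of the orbit $Gz$. Integrating over the fibres, and subdividing geodesics, we get
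\[
|G_{R-1}|\leq v(R)\leq|G_{R+1}|,\qquad G_j\subset jG_3\quad(j=1,2,\dots).
\]
Let $B=G_{R_0+1}$. By \eqref{e:doubling}, $|5B|\leq Cv(R_0)\leq C|B|$. Choose a maximal set $\Sigma\subset4B$ such that the translates $\gamma+B$, for $\gamma\in\Sigma$, are disjoint. Then $\Sigma$ has $J\leq C$ elements, and $4B\subset\Sigma+2B$. By induction, $(2j)B\subset(j-1)\Sigma+2B$. As $G$ is abelian, $(j-1)\Sigma$ has at most $j^J$ elements. Hence
\begin{equation}\label{e:poly}
v(j-1)\leq|G_j|\leq|(2j)B|\leq Cj^Jv(R_0).
\end{equation}

\proofpart{III}{Exponential growth}
Suppose that $v(R+1)\leq1/2$. The function $\min\{1,(R+1-d_E(z,\cdot))_+\}$ has variance at least $v(R)/2$, and energy at most $v(R+1)-v(R)$. By Lemma \ref{l:gap}, $v(R+1)\geq(1+c)v(R)$.

Iterating from $R_0$ and comparing with \eqref{e:poly}, we find $R_1\leq C$ such that $v(R_1)>1/2$. Then $|G_{R_1+1}|>1/2$, so this set meets each of its translates. Thus $G_{2R_1+2}=G$, and $\diam(E)\leq C$. Finally, \eqref{e:harnack} gives $\sup u_1\leq C\inf u_2\leq C$.
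\end{proof}

Next, we show that the entropy decreases no faster than on an $n$-dimensional manifold, although $E$ has dimension $n+k$.

\begin{Lemma}\label{l:entropy}
We have $\Ent(u_0)-\Ent(u_1)\leq n\log(1/r)+C$.
\end{Lemma}

\begin{proof}
Write $f_a=\partial_af$. By \eqref{e:comm}, \eqref{e:L} and the antisymmetry of $F^a$,
\[
\cL|Df|^2=2|D^2f|^2+2\Ric(Df,Df)+\sum_a\big(4F^a_{ij}D_if_aD_jf-2\lambda^af_a\langle\omega^a,Df\rangle\big).
\]
We have $F^a_{ij}D_iD_ju=\sum_{a'}\langle F^a,F^{a'}\rangle f_{a'}u$. So an integration by parts gives
\[
\sum_a\int F^a_{ij}D_if_aD_ju=\int\Big(\sum_a\lambda^af_a\langle\omega^a,Df\rangle-\Big|\sum_af_aF^a\Big|^2\Big)u.
\]
Therefore, by \eqref{e:L},
\[
I'=\int\Big(-2|D^2f|^2-2\Ric(Df,Df)+4\Big|\sum_af_aF^a\Big|^2-2\sum_a\lambda^af_a\langle\omega^a,Df\rangle\Big)u.
\]
Now $\int(\Delta_Hf)u=-I$, so $\int|D^2f|^2u\geq I^2/n$. Also, $|f_a|\leq L_a/2$ by \eqref{e:band}. With \eqref{e:V}, we obtain
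\[
I'\leq-\frac2nI^2+C(I+1)+\mathcal E(t),
\qquad
\mathcal E(t)\coloneqq\int V^2u_t=\int_{\hat M}q\,P_t(V^2)\,d\hat m.
\]
By \eqref{e:V} again, $\int_0^1(t+r^2)\mathcal E(t)\,dt\leq C$. By \eqref{e:fisher} and $L_a\leq1/r$, we have $I(0)\leq C/r^2$.

For $t\in[0,1]$, let $T=t+r^2\leq2$. Then
\[
\Big(T^2I-\frac n2T\Big)'\leq-\frac2n\Big(TI-\frac n2\Big)^2+CT^2(I+1)+T^2\mathcal E\leq CT+T^2\mathcal E.
\]
Integrating, we find
\[
I(t)\leq\frac n{2T}+\frac{Cr^2}{T^2}+C+\frac1{T^2}\int_0^t(t'+r^2)^2\mathcal E(t')\,dt'.
\]
By Fubini's theorem, the integral of the last term over $[0,1]$ is at most $\int_0^1(t'+r^2)\mathcal E(t')\,dt'\leq C$. Hence $\int_0^1I\leq n\log(1/r)+C$, and the claim follows from \eqref{e:L}.
\end{proof}

We can now return to $M$. Fix an orthonormal basis of eigenforms for the coexact eigenspaces with eigenvalue at most $1$, and let the $\rho_a$ be their scales.

\begin{Proposition}\label{p:ball}
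For every $x\in M$ and $r\in(0,1]$,
\[
m(B_r(x))\geq c\,r^n\prod_l\frac1{r+\sigma_l}\prod_a\frac1{r+\rho_a}.
\]
\end{Proposition}

\begin{proof}
We discard the forms with $\rho_a>\epsilon/k_0$, since their factors are bounded above. For the others, let $L_a=\min\{1/r,\ \epsilon/(k_0\rho_a)\}$. These data are admissible, and $L_a\geq c/(r+\rho_a)$. Choose $\hat x$ over $x$.

By Jensen's inequality, $\Ent(u_0)\geq-\int\varphi u_0-\log\int e^{-\varphi}$ for every bounded function $\varphi$. We take
\[
\varphi(y,\tau)=(1+\sqrt{nK})\,d(\hat x,y)/r+\sum_aL_a|\tau_a|.
\]
Then $\int\varphi u_0\leq C$, by \eqref{e:fisher} and Lemma \ref{l:noise}. The Bishop--Gromov inequality on $\hat M$ gives $\int e^{-\varphi}\leq C\hat m(B_r(\hat x))/\prod_aL_a$. On the other hand, $\Ent(u_1)\leq C$ by Proposition \ref{p:soul}. So Lemma \ref{l:entropy} yields
\[
\hat m(B_r(\hat x))\geq c\,r^n\prod_aL_a.
\]
We conclude with Lemma \ref{l:cover}.
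\end{proof}

Proposition \ref{p:ball} says that $M$ has at most $n-1$ dimensions above the scale of an eigenform. Feeding this back into the heat kernel bound produces the exponent $n-3$.

\begin{Lemma}\label{l:scale}
If a form of our basis has eigenvalue $\lambda$ and scale $\rho$, then $\rho\leq C\Psi(\lambda)$.
\end{Lemma}

\begin{proof}
Let $t_0=(\kappa\rho)^2$, where $\kappa=\kappa(n,K)>0$ is small, so that $t_0\leq1$. By \eqref{e:rho} and the Cauchy--Schwarz inequality, the times $t\leq t_0$ contribute at most $C\sqrt{t_0}=C\kappa\rho$ to $\rho$ in Definition \ref{d:scale}. We fix $\kappa$ so that this is at most $\rho/2$.

For the remaining times, let $\Theta=\int_{t_0}^2t\,(\sup p_t)\,dt$. Then $\int_{t_0}^1tP_t(|F|^2)\,dt\leq\lambda\Theta$. Moreover,
\[
\Big(\int_{t_0}^1P_t|F|(x)\,dt\Big)^2\leq\lambda\Big\|\int_{t_0}^1p_t(x,\cdot)\,dt\Big\|^2=\lambda\int_{t_0}^1\!\int_{t_0}^1p_{t+t'}(x,x)\,dt\,dt'\leq\lambda\Theta.
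\]
Hence $\rho^2\leq16\lambda\Theta$.

Every factor in the two products of Proposition \ref{p:ball} is at least $c$. Keeping only the one which contains $\rho$, we get $m(B_r(x))\geq cr^{n-1}$ for $\kappa\rho\leq r\leq1$. By \eqref{e:upper}, $\Theta\leq C\int_{t_0}^2t^{(3-n)/2}\,dt$. Therefore
\[
\rho^2\leq C\lambda\ \ (n\leq4),\qquad
\rho^2\leq C\lambda\log(2/t_0)\ \ (n=5),\qquad
\rho^2\leq C\lambda\rho^{5-n}\ \ (n\geq6).
\]
When $n=5$, we have $t_0\geq c\lambda$ by \eqref{e:rho}. The lemma follows in all three cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
There are at most $k_0$ eigenvalues in $[0,1]$, and those of exact forms are at least $c$. So Proposition \ref{p:ball} and Lemma \ref{l:scale} give
\begin{equation}\label{e:final}
m(B_r(x))\geq c\,r^n\prod_l\frac1{r+\sigma_l}\prod_{\lambda_j\leq1}\frac1{r+\Psi(\lambda_j)}\qquad(0<r\leq1).
\end{equation}
As $r\to0$, the quotient $m(B_r(x))/r^n$ tends to $c(n)/\vol(M)$. The theorem now follows from \eqref{e:mink}.
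\end{proof}

\begin{proof}[Proof of Corollary \ref{corA}]
We have $\Psi\leq1$, $\vol(\Alb(M))\leq C$ and $v\leq C$. So the case $n\neq5$ follows directly from Theorem \ref{thmA}. If $n=5$ and $\lambda_1\leq1$, then $v^2\leq C\lambda_1\log(e/\lambda_1)$. In particular, $\lambda_1\geq cv^4$, and so $\log(e/\lambda_1)\leq C\log(2+1/v)$.
\end{proof}

\begin{Remark}
Suppose that $|\sec|\leq K$ as well. Then Bochner's formula for the eigenform $F$ and \eqref{e:mean} give $|F|^2\leq C\lambda$, so $\rho\leq C\sqrt\lambda$. In this case, Theorem \ref{thmA} holds with $\Psi(\lambda)=\sqrt\lambda$ in every dimension.
\end{Remark}

\subsection{Proof of Theorem \ref{thmB}}

After passing to a subsequence, we may assume that $b_1(M_i)=b$ and that the index $\nu$ is constant. We may also assume that $\sigma_1,\dots,\sigma_\ell$ tend to $0$, while $\sigma_{\ell+1},\dots,\sigma_b$ are bounded away from $0$. Let $k=\max\{j-b,0\}$, so that $\lambda_1,\dots,\lambda_k$ tend to $0$.

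First, we bound the dimension of $X$. Fix $r\in(0,1]$. By \eqref{e:final}, for large $i$, every $r$-ball of $M_i$ has measure at least $cr^{n-k-\ell}$. So a $3r$-separated subset of $X$ has at most $Cr^{-(n-k-\ell)}$ points. Hence
\begin{equation}\label{e:dim}
\dim X\leq n-k-\ell.
\end{equation}

Next, we pass the non-collapsed part of the Albanese map to the limit. By \eqref{e:dual}, the harmonic forms $\nu e_l^*$ with $l>\ell$ have integral periods and bounded norms. Integrating them defines maps $\mathcal A_i\colon M_i\to(\R/\Z)^{b-\ell}$, which are uniformly Lipschitz by \eqref{e:bochner}. The image of $H_1(M_i;\Z)$ under $\mathcal A_i$ has rank $b-\ell$. So there are $b-\ell$ loops in $M_i$, of length at most $3$, whose images are linearly independent in homology.

By the Arzel\`a--Ascoli theorem, along a subsequence, $\mathcal A_i$ converges to a Lipschitz map $\mathcal A\colon X\to(\R/\Z)^{b-\ell}$, and these loops converge to loops in $X$. Uniformly close loops in a torus are homotopic. Thus the images of the limit loops under $\mathcal A$ are linearly independent, and $b_1(X)\geq b-\ell$. Together with \eqref{e:dim}, this gives
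\[
j\leq b+k\leq b_1(X)+\ell+k\leq b_1(X)+n-\dim X.\qquad\qed
\]

\subsection{Proof of Theorem \ref{thmC}}

It suffices to obtain bounded diameter, since a fixed rescaling then gives $\diam\leq1$. In this section, the constants depend only on $n$.

\proofpart{I}{Dimensions $n\leq5$}
Shrink the Hopf fibres of the round $S^3$ by a factor $\varepsilon$. The curvature and the diameter stay bounded, and the volume is comparable to $\varepsilon$. The unit vertical form $\alpha$ satisfies $d\alpha=\pm2\varepsilon*\alpha$, so it is an eigenform with eigenvalue $4\varepsilon^2$. We take the product with a fixed flat torus of dimension $n-3$.

\proofpart{II}{Dimensions $n\geq6$}
We use Anderson's surgery on a flat torus \cite{A92}. Fix a smooth function $\zeta\colon\R\to[0,1]$ which equals $1$ for $r\leq1/8$ and $0$ for $r\geq1/4$. For $\varepsilon<1/16$ and $r\geq\varepsilon$, let
\[
U(r)=1-\zeta(r)(\varepsilon/r)^{n-3},
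\qquad
g=U^{-1}dr^2+U\,d\tau^2+r^2g_{S^{n-2}},
\]
where $\tau$ has period $4\pi\varepsilon/(n-3)$.

For $r\leq1/8$, this is the Riemannian Schwarzschild metric. It is Ricci flat and closes up smoothly at $r=\varepsilon$. For $r\geq1/4$, it is the flat metric of $\R^{n-1}\times S^1$. In between, $|\Ric|\leq C\varepsilon^{n-3}$. We glue the region $r\leq1/3$ into $(\R/\Z)^{n-1}\times S^1$, in place of the product of a ball and the circle. The result is a closed manifold of bounded diameter, whose volume is comparable to $\varepsilon$.

The form $\alpha=U\,d\tau$ is dual to the Killing field $\partial_\tau$. A harmonic form $\xi$ is closed and invariant under the circle action, so $\xi(\partial_\tau)$ is constant. This constant is zero, because $\partial_\tau$ vanishes at $r=\varepsilon$. Hence $\alpha$ is orthogonal to all harmonic forms. It is also coclosed, and $\int|\alpha|^2\,dm\geq c$. Finally, $|d\alpha|=|U'|\leq C\varepsilon^{n-3}r^{2-n}$, so
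\[
\lambda_1\leq C\int|d\alpha|^2\,dm\leq C\int_\varepsilon^{1/4}\varepsilon^{2n-6}r^{2-n}\,dr\leq C\varepsilon^{n-3}.\qquad\qed
\]

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{l:noise}]
Let $\zeta\geq0$ be a non-zero Schwartz function on $\R$ whose Fourier transform has compact support. Let $\eta=\zeta*(1+|\cdot|)^{-3}$. Then $\eta>0$, the integral $\int(1+|\tau|)\eta$ is finite, and
\[
\eta(\tau-\tau')\leq(1+|\tau'|)^3\eta(\tau).
\]
Choose a Schwartz function $\kappa$ whose Fourier transform is $1$ on the support of $\hat\zeta$. Then $\eta=\kappa*\eta$, so $\eta^{(j)}=\kappa'*\eta^{(j-1)}$. By induction,
\[
|\eta^{(j)}|\leq A^j\eta,\qquad\text{where }A=\int(1+|\tau|)^3|\kappa'(\tau)|\,d\tau.
\]
Let $\eta_L$ be the $2\pi$-periodization of $\tau\mapsto\eta(\theta L\tau/A)$, normalized to have mean $1$. It satisfies the required bounds on the derivatives and on the first moment. Its Fourier coefficients obey $|s|^j|\hat\eta_L(s)|\leq(\theta L)^j$ for all $j$, so they vanish for $|s|>\theta L$.
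\end{proof}

\end{document}
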